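# Polar homogeneous foliations of all symmetric spaces of noncompact type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to isometric congruence, the polar homogeneous foliations of every Riemannian symmetric space of noncompact type. There is no restriction on the rank, the codimension or the sections, and the space may be reducible. In rank one the same method determines the polar actions that fix a point at infinity, with singular orbits allowed.

## 1. Introduction

Let $M$ be a symmetric space of noncompact type. A closed connected group $H$ of isometries acts *polarly* if there is a complete connected submanifold, called a *section*, that meets every orbit and always does so orthogonally. If moreover all orbits have the same dimension, they form a *polar homogeneous foliation*. We include the foliation by points and the foliation with one leaf.

### Previous results

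Berndt and Díaz-Ramos [BD] proved that $\mathbb CH^n$ has exactly $2n+1$ polar homogeneous foliations up to congruence. The other known classifications are the following.

* **Rank one.** Díaz-Ramos and Lorenzo-Naveiro [DL2] recently settled the remaining spaces $\mathbb HH^n$ and $\mathbb OH^2$.
* **Flat sections.** This case is due to Berndt, Díaz-Ramos and Tamaru [BDT]. For codimension one see Berndt–Tamaru [BT] and Solonenko [So1].
* **Codimension two, $M$ irreducible.** This case is due to Díaz-Ramos and Lorenzo-Naveiro [DL1].

These results leave open the case of higher rank and non-flat sections of dimension at least three.

With singular orbits allowed, polar actions are classified on $\mathbb RH^n$ by Wu [Wu], and on $\mathbb CH^n$ by Díaz-Ramos, Domínguez-Vázquez and Kollross [DDK]. On $\mathbb HH^n$ and $\mathbb OH^2$ the known results concern cohomogeneity one (see [SS]) and actions preserving a proper totally geodesic submanifold [Ko1, Ko2].

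### New results

Let $G$ be the identity component of the isometry group and $K$ the stabilizer of a point $o$. The metrics on the irreducible factors of $M$ may be scaled arbitrarily. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition and $\mathfrak g=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$ an Iwasawa decomposition. The symbol $\ominus$ denotes orthogonal complement.

Write $\Delta\supset\Delta^+\supset\Lambda$ for the restricted, positive and simple roots. Let $m_\lambda=\dim\mathfrak g_\lambda$, and let $h_\lambda\in\mathfrak a$ be the vector dual to $\lambda$. For $\Psi\subset\Lambda$, let $\Delta_\Psi$ be the set of roots in the span of $\Psi$, and let $\Delta_\Psi^+=\Delta_\Psi\cap\Delta^+$. For $\alpha\in\Lambda$ put
$$d_\alpha=\frac{m_\alpha}{1+m_{2\alpha}}.$$
This is the largest dimension of an abelian subspace of $\mathfrak g_\alpha$.

**Definition.** Let $\mathfrak b\subset\mathfrak a$ be a subspace and $k\colon\Lambda\to\mathbb Z_{\ge0}$ a function with support $\Phi$. The pair $(\mathfrak b,k)$ is *admissible* if every $\alpha\in\Phi$ satisfies at least one of the following conditions.

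* **(a)** $\alpha$ is orthogonal to all other roots in $\Phi$, $k_\alpha\le d_\alpha$, and either $h_\alpha\in\mathfrak b$ or $h_\alpha\perp\mathfrak b$.
* **(b)** $k_\alpha=m_\alpha$ and $h_\alpha\in\mathfrak b$.

Given an admissible pair, let $\Theta$ be the set of $\alpha\in\Phi$ satisfying (a), and let $\Psi=\Phi\setminus\Theta$. For each $\alpha\in\Theta$ choose an abelian subspace $\mathfrak v_\alpha\subset\mathfrak g_\alpha$ of dimension $k_\alpha$. Set
$$\mathfrak w=\bigoplus_{\lambda\in\Delta^+_\Psi}\mathfrak g_\lambda\oplus\bigoplus_{\alpha\in\Theta}\mathfrak v_\alpha,\qquad
\mathfrak f_{\mathfrak b,k}=(\mathfrak a\ominus\mathfrak b)\oplus(\mathfrak n\ominus\mathfrak w).$$

Let $\Gamma$ be the finite group of transformations of $\mathfrak a$ induced by the isometries of $M$ that fix $o$ and preserve $\mathfrak a$ and $\mathfrak n$. It permutes $\Lambda$, so it acts on admissible pairs. By [So2], it consists of the symmetries of the Dynkin diagram that preserve root lengths and multiplicities.

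**Theorem A.** *Let $M$ be any symmetric space of noncompact type.*

1. *For each admissible pair, $\mathfrak f_{\mathfrak b,k}$ is a subalgebra, and the orbits of the corresponding connected group form a polar homogeneous foliation $\mathcal F_{\mathfrak b,k}$. Its congruence class does not depend on the choice of the $\mathfrak v_\alpha$.*
2. *Every polar homogeneous foliation of $M$ is congruent to some $\mathcal F_{\mathfrak b,k}$.*
3. *$\mathcal F_{\mathfrak b,k}$ and $\mathcal F_{\mathfrak b',k'}$ are congruent if and only if $(\mathfrak b,k)$ and $(\mathfrak b',k')$ lie in the same $\Gamma$-orbit.*

The examples in (1) combine known constructions: the rank one examples of [BD, DL2], products, and extension from boundary components [BDT, DV]. The main new assertions are (2) and (3). Their proofs use none of the earlier classifications.

For $M=\mathbb FH^n$ there is one simple root $\alpha$, and $d_\alpha=n-1$. There are $2n$ admissible pairs with $k_\alpha\le n-1$. If $\mathbb F\ne\mathbb R$ there is exactly one more, namely $(\mathfrak a,m_\alpha)$. This recovers the number $2n+1$ of [BD, DL2].

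Our second theorem allows singular orbits. Let $K_0$ be the centralizer of $\mathfrak a$ in $K$.

**Theorem B.** *Let $M$ have rank one, with simple root $\alpha$. Let $Q\subset K_0$ be a compact connected subgroup, and let $F$ be the connected group with one of the following Lie algebras.*

* **(I)** *$\mathfrak f=(\mathfrak a\ominus\mathfrak b)\oplus(\mathfrak n\ominus\mathfrak v)$. Here $\mathfrak b\in\{0,\mathfrak a\}$, and $\mathfrak v\subset\mathfrak g_\alpha$ is a $Q$-invariant subspace on which $Q$ acts polarly with an abelian section.*
* **(II)** *$\mathfrak f=\mathfrak a\oplus(\mathfrak g_{2\alpha}\ominus\mathfrak z)$. Here $0\neq\mathfrak z\subset\mathfrak g_{2\alpha}$ is $Q$-invariant, and $Q$ acts polarly on $\mathfrak g_\alpha\oplus\mathfrak z$ with a section that is the sum of an abelian subspace of $\mathfrak g_\alpha$ and a line in $\mathfrak z$.*

*Then $QF$ acts polarly on $M$. Conversely, every nontrivial polar action on $M$ that fixes a point at infinity is orbit equivalent to one of these.*

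Examples of this kind appear in [DDK, Ko3]. The new part is the converse for $\mathbb HH^n$ and $\mathbb OH^2$. In rank one, a closed connected group with no fixed point at infinity is reductive algebraic, and that case is treated in [Ko1, Ko2]. Theorem B handles the remaining case. Like [DDK, Theorem A], it describes the actions in terms of polar representations; we do not enumerate these representations.

## 2. Preliminaries

Let $\theta$ be the Cartan involution. Extend the metric on $\mathfrak p=T_oM$ to the $\theta$-invariant inner product on $\mathfrak g$ for which $(\operatorname{ad}X)^*=-\operatorname{ad}\theta X$. Write
$$\bar X=\tfrac12(X-\theta X),\qquad \hat X=\tfrac12(X+\theta X).$$
The map $X\mapsto\bar X$ is an isomorphism $\mathfrak a\oplus\mathfrak n\to\mathfrak p$. It is the identity on $\mathfrak a$ and a homothety from $\mathfrak n$ onto $\mathfrak p\ominus\mathfrak a$.

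For $T\in\mathfrak k$ and $\xi,\eta\in\mathfrak p$ we have
$$\langle[T,\xi],\eta\rangle=-\langle T,[\xi,\eta]\rangle.\tag{1}$$
Let $\lambda,\mu\in\Delta^+$, $X\in\mathfrak g_\lambda$, $Y\in\mathfrak g_\mu$, $Z\in\mathfrak g_{\lambda+\mu}$ and $C\in\mathfrak a$. Then $[\theta X,X]=|X|^2h_\lambda$, and
$$[C,\bar X]=\lambda(C)\hat X,\qquad [C,\hat X]=\lambda(C)\bar X,\qquad 4[\bar X,\bar Y]=(1+\theta)\big([X,Y]-[\theta X,Y]\big).\tag{2}$$
Let a subscript $\mathfrak a$ denote orthogonal projection to $\mathfrak a$. From (1) and (2) we obtain
$$[T,\bar X]_{\mathfrak a}=\langle T,X\rangle h_\lambda,\tag{3}$$
$$4\langle[\bar X,\bar Y],Z\rangle=\langle[X,Y],Z\rangle=4\langle[\bar X,\bar Z],Y\rangle.\tag{4}$$

We use three standard facts about root spaces.

**(R1)** Let $0\ne X\in\mathfrak g_\alpha$, $\lambda\in\Delta$ and $q=2\langle\lambda,\alpha\rangle/|\alpha|^2$. If $q>0$, then $[X,\mathfrak g_{\lambda-\alpha}]=\mathfrak g_\lambda$. If $q<0$, then $(\operatorname{ad}X)^{-q}$ is injective on $\mathfrak g_\lambda$. Both statements follow from the representation theory of $\mathfrak{sl}_2$. In particular, for $\Psi\subset\Lambda$, the spaces $\mathfrak g_\alpha$ with $\alpha\in\Psi$ generate $\bigoplus_{\lambda\in\Delta_\Psi^+}\mathfrak g_\lambda$.

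**(R2)** Let $\mathfrak g^\Psi$ be the subalgebra generated by the $\mathfrak g_{\pm\alpha}$ with $\alpha\in\Psi$. Then
$$\mathfrak p^\Psi:=\mathfrak g^\Psi\cap\mathfrak p=\operatorname{span}\{h_\alpha:\alpha\in\Psi\}\oplus\bigoplus_{\lambda\in\Delta_\Psi^+}\bar{\mathfrak g}_\lambda$$
is a Lie triple system, tangent to the boundary component $M_\Psi$. Mutually orthogonal sets of simple roots give commuting subalgebras.

**(R3)** For $\alpha\in\Lambda$ we have $M_{\{\alpha\}}=\mathbb FH^{d_\alpha+1}$ with $\dim\mathbb F=1+m_{2\alpha}$. The abelian subspaces of $\mathfrak g_\alpha\cong\mathbb F^{d_\alpha}$ are the totally real ones; for $\mathbb F=\mathbb O$ these are the subspaces of dimension at most one. The connected group with Lie algebra $\mathfrak k_0\cap\mathfrak g^{\{\alpha\}}$ acts on $\mathfrak g_\alpha$ as $SO(d_\alpha)$, $U(d_\alpha)$, $Sp(d_\alpha)Sp(1)$ or $Spin(7)$. Hence it is transitive on the abelian subspaces of each dimension.

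If $\mathfrak v\subset\mathfrak g_\alpha$ is abelian and $\xi\in\mathbb Rh_\alpha\oplus\bar{\mathfrak g}_{2\alpha}$, then $\mathbb R\xi\oplus\bar{\mathfrak v}$ is totally real. It is therefore a Lie triple system, tangent to a real hyperbolic space (possibly a line or a point).

We also use the standard polarity criterion; see [DDK, Proposition 2.3].

**(P)** Let $H\subset G$ be closed and connected. Its slice representation is the action of the connected isotropy group $H_o^0$ on $\nu=\mathfrak p\ominus\bar{\mathfrak h}$. If $H$ acts polarly, then this representation is polar. Every section $\mathfrak s\subset\nu$ of it is then tangent to a section of $H$, and
$$[[\mathfrak s,\mathfrak s],\mathfrak s]\subset\mathfrak s,\qquad[\mathfrak s,\mathfrak s]\perp\mathfrak h.\tag{5}$$
Conversely, if the slice representation has a section $\mathfrak s$ satisfying (5), then $H$ acts polarly with section $\exp_o\mathfrak s$.

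The criterion holds for every scaling of the factors. It rests on the fact that a Killing field $X$ is everywhere normal to a totally geodesic submanifold $\exp_o\mathfrak s$ exactly when $X\perp\mathfrak s+[\mathfrak s,\mathfrak s]$.

If $\mathfrak f\subset\mathfrak a\oplus\mathfrak n$ is a subalgebra, the corresponding connected group $F\subset AN$ is closed and acts freely. Thus $F$ acts polarly if and only if $\mathfrak s=\mathfrak p\ominus\bar{\mathfrak f}$ satisfies (5) with $\mathfrak h=\mathfrak f$. We then call $\mathfrak f$ *polar*.

## 3. The examples: proof of Theorem A(1)

Suppose $\lambda,\mu\in\Delta^+$ and $\mathfrak w\cap\mathfrak g_{\lambda+\mu}\neq0$. Since $\lambda+\mu$ is not simple, it lies in $\Delta_\Psi^+$. Then $\lambda$ and $\mu$ also lie in $\Delta_\Psi^+$, so $\mathfrak g_\lambda,\mathfrak g_\mu\subset\mathfrak w$. It follows that $\mathfrak n\ominus\mathfrak w$ is an ideal of $\mathfrak a\oplus\mathfrak n$. Hence $\mathfrak f=\mathfrak f_{\mathfrak b,k}$ is a subalgebra.

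Put $\mathfrak b_0=\mathfrak b\cap\bigcap_{\alpha\in\Phi}\ker\alpha$. By admissibility, the normal space at $o$ is
$$\mathfrak s=\mathfrak b\oplus\bar{\mathfrak w}=\mathfrak b_0\oplus\mathfrak p^\Psi\oplus\bigoplus_{\alpha\in\Theta}\mathfrak s_\alpha,\qquad
\mathfrak s_\alpha=(\mathfrak b\cap\mathbb Rh_\alpha)\oplus\bar{\mathfrak v}_\alpha .$$
By (R2) and (R3), the summands are mutually commuting Lie triple systems. By (2),
$$[\mathfrak p^\Psi,\mathfrak p^\Psi]\subset\mathfrak k_0\oplus\bigoplus_{\lambda\in\Delta_\Psi^+}\hat{\mathfrak g}_\lambda,\qquad
[\mathfrak s_\alpha,\mathfrak s_\alpha]\subset\mathfrak k_0\oplus\hat{\mathfrak v}_\alpha.$$
These spaces are orthogonal to $\mathfrak f$, so $\mathfrak f$ is polar. The section is the product of a Euclidean space, the boundary component $M_\Psi$, and one real hyperbolic space for each $\alpha\in\Theta$.

For $\alpha\in\Theta$, the group in (R3) fixes $\mathfrak a$ and preserves every root space. By (R2), it acts trivially on $\mathfrak g_\beta$ for $\beta\in\Phi\setminus\{\alpha\}$. It can therefore move $\mathfrak v_\alpha$ to any other choice without changing the remaining data. ∎

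## 4. Splitting off the compact part

Fix a subspace $\mathfrak a_1\subset\mathfrak a$ and a vector $C_0\in\mathfrak a_1$ with $\alpha(C_0)\ge0$ for all $\alpha\in\Lambda$. Let $\mathfrak k_1$ be the centralizer of $\mathfrak a_1$ in $\mathfrak k$, and set
$$\mathfrak n_1=\bigoplus_{\lambda(C_0)>0}\mathfrak g_\lambda,\qquad \mathfrak r=\mathfrak k_1\oplus\mathfrak a_1\oplus\mathfrak n_1.\tag{6}$$
Then $\mathfrak r$ is a subalgebra, with ideals $\mathfrak n_1$ and $\mathfrak a_1\oplus\mathfrak n_1$.

**Proposition 1.** *Suppose $H$ acts polarly and $\mathfrak h\subset\mathfrak r$. Then a conjugate of $H$ has the same orbits as a group $QF$ with the following properties.*

* *$F\subset AN$ is connected, and $\mathfrak f$ is normalized by its projection $\mathfrak d$ to $\mathfrak a$.*
* *$Q$ is compact and connected, normalizes $F$, and has Lie algebra contained in $\mathfrak k_1$.*

The main point is Step 2 below. Conjugating by $\exp(-tC_0)$ makes the nilpotent term in the polarity condition tend to zero, while the compact term stays constant.

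*Proof.* **Step 1: normalization.** Let $\mathfrak l$ be the projection of $\mathfrak h$ to $\mathfrak k_1\oplus\mathfrak a_1$ along $\mathfrak n_1$. It is unchanged when $H$ is conjugated by an element of $\exp\mathfrak n_1$. The Lie algebra $\mathfrak k_1\oplus\mathfrak a_1$ has an invariant inner product, so $\mathfrak l=\mathfrak l'\oplus\mathfrak l_0$ with $\mathfrak l'$ semisimple and $\mathfrak l_0$ central.

A Levi subalgebra of $\mathfrak h$ projects isomorphically onto $\mathfrak l'$, so it is a Levi subalgebra of $\mathfrak l'\oplus\mathfrak n_1$. By Malcev's conjugacy theorem, we may conjugate by an element of $\exp\mathfrak n_1$ and assume $\mathfrak l'\subset\mathfrak h$.

For $T+C\in\mathfrak k_1\oplus\mathfrak a_1$, the operator $\operatorname{ad}(T+C)$ is normal, with skew part $\operatorname{ad}T$ and symmetric part $\operatorname{ad}C$. In particular $\mathfrak l_0$ is diagonalizable on $\mathfrak g^{\mathbb C}$. Choose $D\in\mathfrak l_0$ at which distinct weights of $\mathfrak l_0$ take distinct values.

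Let $\mathfrak m$ be the centralizer of $\mathfrak l'$ in $\mathfrak n_1$, with descending central series $\mathfrak m=\mathfrak m^1\supset\mathfrak m^2\supset\cdots$. By complete reducibility under $\mathfrak l'$, there is an element $D+U\in\mathfrak h$ with $U\in\mathfrak m$. If $U=U_0+[D,Y]$ with $[D,U_0]=0$ and $Y\in\mathfrak m^j$, then
$$e^{\operatorname{ad}Y}(D+U)\in D+U_0+\mathfrak m^{j+1}.$$
Since $\operatorname{ad}D$ is semisimple on each $\mathfrak m^j$, we can apply this successively for $j=1,2,\dots$ and arrange that $[D,U]=0$. These conjugations fix $\mathfrak l'$.

Now $\operatorname{ad}D$ is the semisimple part of $\operatorname{ad}(D+U)$, so it preserves $\mathfrak h$. By the choice of $D$, all of $\mathfrak l_0$ normalizes $\mathfrak h$, and hence so does $\mathfrak l$. An invariant subspace of a normal operator is invariant under its adjoint. Therefore the projections $\mathfrak q\subset\mathfrak k_1$ and $\mathfrak d\subset\mathfrak a_1$ of $\mathfrak l$ both normalize $\mathfrak h$.

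Let $\mathfrak f$ be the projection of $\mathfrak h$ to $\mathfrak a_1\oplus\mathfrak n_1$ along $\mathfrak k_1$. Then
$$\mathfrak q+\mathfrak h=\mathfrak q\oplus\mathfrak f,\qquad \mathfrak f=(\mathfrak q+\mathfrak h)\cap(\mathfrak a_1\oplus\mathfrak n_1).$$
So $\mathfrak f$ is a subalgebra normalized by $\mathfrak q$ and by $\mathfrak d$, and its projection to $\mathfrak a$ is $\mathfrak d$.

**Step 2: contraction.** Let $\mathfrak s$ be a section of the slice representation of $H$. We claim that
$$\mathfrak q\perp[\mathfrak s,\mathfrak s].\tag{7}$$

Put $a_t=\exp(-tC_0)$. Each group $H^t=a_tHa_t^{-1}$ acts polarly. The map $\operatorname{Ad}(a_t)$ preserves $\mathfrak r$ and fixes $\mathfrak r\cap\mathfrak k=\mathfrak k_1$ pointwise. So all the groups $H^t$ have the same isotropy algebra $\mathfrak h\cap\mathfrak k\subset\mathfrak q$ at $o$.

The tangent space of $H^t\cdot o$ at $o$ is $\overline{\operatorname{Ad}(a_t)\mathfrak f}$. This is a $\mathfrak q$-submodule of $\mathfrak p$ isomorphic to $\mathfrak f$. By complete reducibility, the normal spaces $\nu_t$ are isomorphic $\mathfrak q$-modules. Taking the orthogonal factor in the polar decomposition of an isomorphism gives $\mathfrak q$-equivariant linear isometries $\iota_t\colon\nu_0\to\nu_t$. These intertwine the slice representations, so $\iota_t\mathfrak s$ is a section of the slice representation of $H^t$.

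Let $T\in\mathfrak q$ and $\xi,\eta\in\mathfrak s$. Choose $T+C+U\in\mathfrak h$ with $C\in\mathfrak a_1$ and $U\in\mathfrak n_1$. By (P) applied to $H^t$,
$$0=\big\langle T+C+\operatorname{Ad}(a_t)U,\,[\iota_t\xi,\iota_t\eta]\big\rangle
=\langle T,[\xi,\eta]\rangle+\big\langle\operatorname{Ad}(a_t)U,\,[\iota_t\xi,\iota_t\eta]\big\rangle .$$
The second equality uses $C\perp\mathfrak k$, formula (1), and the fact that $\iota_t$ is an equivariant isometry. As $t\to\infty$, we have $\operatorname{Ad}(a_t)U\to0$, while $[\iota_t\xi,\iota_t\eta]$ stays bounded. This proves (7).

**Step 3: the orbits.** Let $Q_0$ be the connected group with Lie algebra $\mathfrak q$, and let $Q$ be its closure. The compact group $Q$ normalizes both $H$ and $F$. Since $\mathfrak q+\mathfrak h=\mathfrak q+\mathfrak f$, we have $HQ=QF$.

If $\xi\in\mathfrak s$ is regular for the slice representation, then (1) and (7) give
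$$[\mathfrak q,\xi]\subset\nu_0\ominus\mathfrak s=[\mathfrak h\cap\mathfrak k,\xi].$$
Thus the compact orbit $H_o^0\cdot\xi$ is open in $Q_0\cdot\xi$. It therefore equals $Q_0\cdot\xi$, and hence $Q\cdot\xi$. By density and compactness, $Q\cdot\xi=H_o^0\cdot\xi$ for all $\xi\in\mathfrak s$.

It follows that $HQ\cdot x=H\cdot x$ for every $x$ in the section $\exp_o\mathfrak s$. This section meets every $H$-orbit, so $H$ and $QF$ have the same orbits. ∎

**Corollary 2.** *Every polar homogeneous foliation of $M$ is congruent to the orbit foliation of a polar subalgebra $\mathfrak f\subset\mathfrak a\oplus\mathfrak n$ that is normalized by its projection to $\mathfrak a$.*

*Proof.* We use two known results, as in [BD, §4]. First, the leaves of a homogeneous foliation of a Hadamard manifold are the orbits of a closed connected solvable group $H$ [BDT]. Second, by Mostow [Mo], every solvable subalgebra of $\mathfrak g$ is conjugate to a subalgebra of some $\mathfrak t\oplus\mathfrak a_1\oplus\mathfrak n_1$. Here $\mathfrak t\oplus\mathfrak a_1$ is a Cartan subalgebra with $\mathfrak t\subset\mathfrak k$ and $\mathfrak a_1\subset\mathfrak p$, and $\mathfrak n_1$ is the sum of the positive root spaces of $\mathfrak a_1$ for some ordering.

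Choose $C_0\in\mathfrak a_1$ defining this set of positive roots. After conjugating by an element of $K$, we may assume that $\mathfrak a_1\subset\mathfrak a$ and that $C_0$ lies in the closed positive chamber. Then $\mathfrak h$ lies in an algebra of the form (6).

By Proposition 1, we may assume that the leaves are the orbits of $QF$. Since $QF\cdot o=F\cdot o$, every leaf has dimension $\dim F$. As $F$ acts freely and properly, each $F$-orbit is open and closed in the leaf containing it. So it equals that leaf. ∎

## 5. Classification: proof of Theorem A(2)

Let $\mathfrak f$ be as in Corollary 2. Let $\mathfrak d$ be its projection to $\mathfrak a$, and put $\mathfrak b=\mathfrak a\ominus\mathfrak d$ and $\mathfrak s=\mathfrak p\ominus\bar{\mathfrak f}$.

**Lemma 3.** *We have $\mathfrak f=\mathfrak d\oplus(\mathfrak n\ominus\mathfrak w)$, where $\mathfrak w=\bigoplus_{\lambda\in\Delta^+}\mathfrak v_\lambda$ with $\mathfrak v_\lambda\subset\mathfrak g_\lambda$. If $\mathfrak v_\lambda\ne0$, then $h_\lambda\in\mathfrak b$ or $h_\lambda\perp\mathfrak b$.*

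*Proof.* By definition, $\mathfrak b\subset\mathfrak s$. For $B\in\mathfrak b$, the symmetric operator $(\operatorname{ad}B)^2$ on $\mathfrak p$ preserves the Lie triple system $\mathfrak s$. It therefore preserves $\bar{\mathfrak f}$. Since $(\operatorname{ad}B)^2$ commutes with the isomorphism $\mathfrak a\oplus\mathfrak n\to\mathfrak p$, it also preserves $\mathfrak f$.

So $\mathfrak f$ is invariant under the commuting symmetric operators $\operatorname{ad}D$ for $D\in\mathfrak d$ and $(\operatorname{ad}B)^2$ for $B\in\mathfrak b$. One of their joint eigenspaces in $\mathfrak a\oplus\mathfrak n$ is $\mathfrak a$. The others are the sums of root spaces over the classes of the following relation on $\Delta^+$:
$$\lambda\sim\mu\iff\lambda|_{\mathfrak d}=\mu|_{\mathfrak d}\ \text{ and }\ \lambda|_{\mathfrak b}=\pm\mu|_{\mathfrak b}.$$
Hence $\mathfrak f=\mathfrak d\oplus(\mathfrak n\ominus\mathfrak w)$, where $\mathfrak w\subset\mathfrak n$ is the sum of its intersections with these eigenspaces.

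For every $C\in\mathfrak a$, the conjugate $e^{-\operatorname{ad}C}\mathfrak f$ is again polar. Its normal space $\mathfrak b\oplus\overline{e^{\operatorname{ad}C}\mathfrak w}$ is thus a Lie triple system, and it is orthogonal to $\mathfrak d$. Take $X=\sum X_\lambda\in\mathfrak w$ with $X_\lambda\in\mathfrak g_\lambda$, and put $Y=e^{\operatorname{ad}C}X$. For $B\in\mathfrak b$ and $D\in\mathfrak d$, formulas (2) and (3) give
$$0=\big\langle[[B,\bar Y],\bar Y],D\big\rangle=\frac12\sum_{\lambda\in\Delta^+}e^{2\lambda(C)}\lambda(B)\lambda(D)|X_\lambda|^2 .$$

The functions $e^{2\lambda}$ on $\mathfrak a$ are linearly independent. So $X_\lambda\ne0$ forces $\lambda|_{\mathfrak b}=0$ or $\lambda|_{\mathfrak d}=0$; that is, $h_\lambda\perp\mathfrak b$ or $h_\lambda\in\mathfrak b$. For such a root, $\mu\sim\lambda$ implies $\mu=\pm\lambda$, and hence $\mu=\lambda$ by positivity. Thus every joint eigenspace that meets $\mathfrak w$ nontrivially is a single root space. ∎

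Put $\mathfrak u=\mathfrak f\cap\mathfrak n=\mathfrak n\ominus\mathfrak w$. We have $\mathfrak s=\mathfrak b\oplus\bar{\mathfrak w}$ and $[\mathfrak s,\mathfrak s]\perp\mathfrak u$. Both $\mathfrak u$ and $\mathfrak w$ are sums of subspaces of root spaces, so the two equalities in (4) give
$$[\mathfrak w,\mathfrak w]\subset\mathfrak w,\qquad[\mathfrak w,\mathfrak u]\subset\mathfrak u .$$
Since $\mathfrak u$ is a subalgebra, it is an ideal of $\mathfrak n$. The orthogonal projection $\mathfrak n\to\mathfrak w$ is therefore a homomorphism. By (R1), $\mathfrak w$ is generated by the $\mathfrak v_\alpha$ with $\alpha\in\Lambda$.

Put $k_\alpha=\dim\mathfrak v_\alpha$, and let $\Phi$ be the support of $k$. Let $\alpha\in\Phi$. If $\alpha$ is orthogonal to $\Phi\setminus\{\alpha\}$ and $\mathfrak v_\alpha$ is abelian, then $\alpha$ satisfies (a), by Lemma 3 and (R3).

Otherwise, we can find positive roots $\lambda$ and $\lambda-\alpha$ with $\langle\lambda,\alpha\rangle>0$, and vectors
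$$X\in\mathfrak v_\alpha,\qquad Y\in\mathfrak v_{\lambda-\alpha},\qquad 0\ne Z=[X,Y]\in\mathfrak v_\lambda .$$
Indeed, if $\mathfrak v_\alpha$ is not abelian, take $\lambda=2\alpha$. If some $\beta\in\Phi$ has $p=-2\langle\beta,\alpha\rangle/|\alpha|^2>0$, take $\lambda=\beta+p\alpha$. Then choose nonzero $X\in\mathfrak v_\alpha$ and $Y_0\in\mathfrak v_\beta$, put $Y=(\operatorname{ad}X)^{p-1}Y_0$, and apply (R1).

If there were a nonzero $U\in\mathfrak u\cap\mathfrak g_\alpha$, then (R1) would give $\mathfrak g_\lambda=[U,\mathfrak g_{\lambda-\alpha}]\subset\mathfrak u$. This contradicts $Z\ne0$. Hence $\mathfrak v_\alpha=\mathfrak g_\alpha$. Moreover, by (3) and (4),
$$[[\bar Y,\bar Z],\bar X]_{\mathfrak a}=-\tfrac14|Z|^2h_\alpha .$$
The triple bracket lies in $\mathfrak s$, so $h_\alpha\in\mathfrak b$. Thus $\alpha$ satisfies (b). It does not satisfy (a), because either it has a neighbour in $\Phi$ or $k_\alpha=m_\alpha>d_\alpha$.

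Therefore $(\mathfrak b,k)$ is admissible. The space $\mathfrak v_\alpha$ is abelian for $\alpha\in\Theta$ and equals $\mathfrak g_\alpha$ for $\alpha\in\Psi$. By (R1) and (R2), the algebra generated by these spaces is
$$\mathfrak w=\bigoplus_{\lambda\in\Delta_\Psi^+}\mathfrak g_\lambda\oplus\bigoplus_{\alpha\in\Theta}\mathfrak v_\alpha .$$
So $\mathfrak f=\mathfrak f_{\mathfrak b,k}$. ∎

## 6. Congruence: proof of Theorem A(3)

An isometry inducing $w\in\Gamma$ carries a model subalgebra for $(\mathfrak b,k)$ to one for $w\cdot(\mathfrak b,k)$. Together with Theorem A(1), this proves the "if" part.

Conversely, write $\mathfrak f=\mathfrak f_{\mathfrak b,k}$ and $\mathfrak f'=\mathfrak f_{\mathfrak b',k'}$. Suppose an isometry $g$ maps the $F$-orbits onto the $F'$-orbits.

**Step 1: we may assume $\operatorname{Ad}(g)\mathfrak f=\mathfrak f'$.** Let $E$ be the closed group of isometries that preserve each $F'$-orbit. It contains $gFg^{-1}$, and $E=E_oF'$ with $E_o$ compact. So $\operatorname{Ad}(E)\mathfrak f'$ is a compact subset of a Grassmannian of $\mathfrak g$.

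Vinberg's fixed point theorem [Vi] says that a connected linear group which is triangular over $\mathbb R$ has a fixed point in every nonempty closed invariant subset of real projective space. Apply it to $gFg^{-1}$ through the Plücker embedding. After composing $g$ with an element of $E$, we find that $\operatorname{Ad}(g)\mathfrak f$ normalizes $\mathfrak f'$.

The sum $\operatorname{Ad}(g)\mathfrak f+\mathfrak f'$ is then a solvable subalgebra of $\mathfrak e$. It is spanned by elements whose adjoint operators have real eigenvalues. By Lie's theorem all its elements have this property, so it meets $\mathfrak k$ trivially. Its dimension is therefore at most $\dim(E\cdot o)=\dim\mathfrak f'=\dim\mathfrak f$. Hence $\operatorname{Ad}(g)\mathfrak f=\mathfrak f'$.

**Step 2: we may also assume $\operatorname{Ad}(g)\mathfrak a=\mathfrak a$ and $g(o)=o$.** The stabilizer of $\mathfrak f'$ in $\operatorname{Aut}\mathfrak g$ is a real algebraic group. Both $\mathfrak a$ and $\operatorname{Ad}(g)\mathfrak a$ normalize $\mathfrak f'$, so they are Lie algebras of maximal $\mathbb R$-split tori of this group. Such tori are conjugate under its identity component [BoT]. So we may assume $\operatorname{Ad}(g)\mathfrak a=\mathfrak a$. Then $g$ preserves the flat $A\cdot o$, and composing with an element of $A$ gives $g(o)=o$.

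**Step 3: reduction to $\Gamma$.** For $\lambda\in\Delta$ put $\delta(\lambda)=\dim(\mathfrak f\cap\mathfrak g_\lambda)$, and define $\delta'$ in the same way. The isometry $g$ induces an orthogonal map $w$ of $\mathfrak a$. This map permutes $\Delta$, preserves multiplicities, and carries $(\mathfrak b,\delta)$ to $(\mathfrak b',\delta')$.

Suppose $w\Delta^+\ne\Delta^+$. Then $w^{-1}\alpha$ is negative for some $\alpha\in\Lambda$. So $\delta'(\alpha)=0$, which means $k'_\alpha=m_\alpha$ and $\alpha\in\Phi'$. The reflection $s_\alpha$ preserves $\mathfrak b'$, because $h_\alpha\in\mathfrak b'$ or $h_\alpha\perp\mathfrak b'$.

It also preserves $\delta'$. To see this, let $\Omega$ be the connected component of $\Phi'$ containing $\alpha$.

* On $\Delta_\Omega$ we have $\delta'=0$. This is clear if $\alpha\in\Psi'$. If $\alpha\in\Theta'$, then $m_\alpha\le d_\alpha$, so $\Delta_\Omega=\{\pm\alpha\}$.
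* The reflection $s_\alpha$ fixes each root in $\Delta_{\Phi'}\setminus\Delta_\Omega$.
* It permutes $\Delta^+\setminus\Delta_{\Phi'}$, where $\delta'(\lambda)=m_\lambda$. It also permutes the negatives of these roots, where $\delta'=0$.

Since $s_\alpha$ is induced by an element of $K$, we may replace $w$ by $s_\alpha w$. This lowers by one the number of positive roots $\lambda$ with $w^{-1}\lambda$ negative. After finitely many such steps, $w\in\Gamma$. As $k_\alpha=m_\alpha-\delta(\alpha)$, this element carries $(\mathfrak b,k)$ to $(\mathfrak b',k')$. ∎

## 7. Singular orbits in rank one: proof of Theorem B

**The examples are polar.** The isotropy group of $QF$ at $o$ is $Q$. The slice representation has a section $\mathfrak s=\mathfrak b\oplus\bar{\mathfrak c}$ in case (I), and $\mathfrak s=\bar{\mathfrak c}\oplus\mathbb R\bar Z$ in case (II). Here $\mathfrak c\subset\mathfrak g_\alpha$ is abelian and $Z\in\mathfrak z$.

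By (R3), $\mathfrak s$ is a Lie triple system. By (1), $[\mathfrak s,\mathfrak s]\perp\mathfrak q$. By (2), $[\mathfrak s,\mathfrak s]$ lies in $\mathfrak k_0\oplus\hat{\mathfrak v}$ in case (I) and in $\mathfrak k_0\oplus\hat{\mathfrak g}_\alpha$ in case (II). In both cases it is orthogonal to $\mathfrak f$, so (P) applies.

**The converse.** Let $H$ act polarly and nontrivially, fixing a point at infinity. After conjugation, $\mathfrak h\subset\mathfrak k_0\oplus\mathfrak a\oplus\mathfrak n$. By Proposition 1 we may assume $H=QF$ with $Q\subset K_0$. From now on $\mathfrak q$ denotes the Lie algebra of $Q$. Put $\nu=\mathfrak p\ominus\bar{\mathfrak f}$ and $\mathfrak b=\mathfrak a\ominus\mathfrak d$.

If $\mathfrak d=\mathfrak a$, then $\mathfrak a$ normalizes $\mathfrak f$. If $\mathfrak d=0$, then $\mathfrak a\subset\nu$ is fixed by $Q$, so it lies in every section of the slice representation. These sections are Lie triple systems and cover $\nu$. Hence $(\operatorname{ad}h_\alpha)^2$ preserves $\nu$, and therefore $\mathfrak f$. In either case,
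$$\mathfrak f=(\mathfrak a\ominus\mathfrak b)\oplus(\mathfrak g_\alpha\ominus\mathfrak v)\oplus(\mathfrak g_{2\alpha}\ominus\mathfrak z),\qquad
\nu=\mathfrak b\oplus\bar{\mathfrak v}\oplus\bar{\mathfrak z},$$
for some $Q$-invariant subspaces $\mathfrak v\subset\mathfrak g_\alpha$ and $\mathfrak z\subset\mathfrak g_{2\alpha}$.

We need the following form of Dadok's splitting theorem [Da].

> $(\ast)$ The representations of $Q$ on $\mathfrak v$ and $\mathfrak z$ are polar. For *any* sections $\mathfrak c_1\subset\mathfrak v$ and $\mathfrak c_2\subset\mathfrak z$, the space $\mathfrak b\oplus\bar{\mathfrak c}_1\oplus\bar{\mathfrak c}_2$ is a section of $\nu$.

To see this, let $\xi=\xi_0+\xi_1+\xi_2$ be a regular vector, decomposed according to the three summands of $\nu$. Each $\xi_i$ is orthogonal to $[\mathfrak q,\xi]$, so it lies in the section through $\xi$. Thus $[\mathfrak q,\xi_i]\subset[\mathfrak q,\xi]$. It follows that $Q\cdot\xi$ is open and closed in $\prod_iQ\cdot\xi_i$, and hence equals this product. The sections of $\nu$ are the normal spaces of this orbit, which proves $(\ast)$.

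By (P) and (4), $[\mathfrak c_1,\mathfrak c_1]$ is orthogonal to $\mathfrak f\cap\mathfrak g_{2\alpha}$. That is,
$$[\mathfrak c_1,\mathfrak c_1]\subset\mathfrak z.\tag{8}$$
If $\mathfrak z=0$, we are in case (I). Assume from now on that $\mathfrak z\ne0$.

Let $U\in\mathfrak f\cap\mathfrak g_\alpha$. For any $X\in\mathfrak v$ and $Z\in\mathfrak z$, the vectors $\bar X$ and $\bar Z$ lie in a common section, by $(\ast)$. So (P) and (4) give $\langle[X,U],Z\rangle=0$. The same holds for $X\in\mathfrak f\cap\mathfrak g_\alpha$, because $\mathfrak f$ is a subalgebra. Thus $[\mathfrak g_\alpha,U]\perp\mathfrak z$, and (R1) forces $U=0$. Therefore $\mathfrak v=\mathfrak g_\alpha$, and in particular $\mathfrak c_1\neq0$.

For $Z\in\mathfrak g_{2\alpha}$, define a skew-symmetric operator on $\mathfrak g_\alpha$ by $J_ZX=-[\theta X,Z]$. The Jacobi identity gives
$$[X,J_ZX]=2|\alpha|^2|X|^2Z,\tag{9}$$
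so $J_Z$ is invertible for $Z\ne0$. For $X,Y\in\mathfrak g_\alpha$ and $Z,Z'\in\mathfrak g_{2\alpha}$, expanding the brackets gives
$$[h_\alpha,[\bar X,\bar Y]]=|\alpha|^2\,\overline{[X,Y]},\qquad
[h_\alpha,[\bar X,\bar Z]]=\tfrac12|\alpha|^2\,\overline{J_ZX},\qquad
[\bar Z',[\bar X,\bar Z]]=\tfrac14\,\overline{J_{Z'}J_ZX}.\tag{10}$$

Suppose first that $\mathfrak b=\mathfrak a$. By $(\ast)$ and (10), all sections satisfy $[\mathfrak c_1,\mathfrak c_1]\subset\mathfrak c_2$, and $J_Z\mathfrak c_1\subset\mathfrak c_1$ for every $Z\in\mathfrak z$. By (9), $\mathfrak c_2=\mathfrak z$. So $Q$ acts trivially on $\mathfrak z$ and commutes with $J_Z$ for $Z\in\mathfrak z$.

Fix $0\ne Z\in\mathfrak z$ and $T\in\mathfrak q$. Every $X\in\mathfrak g_\alpha$ lies in a section together with $J_ZX$, so $\langle[T,X],J_ZX\rangle=0$. The operator $J_Z\operatorname{ad}T$ on $\mathfrak g_\alpha$ is symmetric, so it vanishes. Hence $Q$ acts trivially on $\mathfrak g_\alpha$. Then $\mathfrak c_1=\mathfrak g_\alpha$ and $\mathfrak c_2=\mathfrak g_{2\alpha}$, so the section is all of $M$. This contradicts the nontriviality of the action.

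Therefore $\mathfrak b=0$. Let $X,Y\in\mathfrak c_1$ and $Z=[X,Y]$. By (8) and $(\ast)$, we may choose $\mathfrak c_2$ to contain $Z$. By (3) and (4),
$$[[\bar X,\bar Y],\bar Z]_{\mathfrak a}=\tfrac14|Z|^2h_{2\alpha}.$$
The section is a Lie triple system orthogonal to $\mathfrak a$, so $Z=0$. Thus $\mathfrak c_1$ is abelian.

Finally, suppose $\mathfrak c_2$ contains orthogonal nonzero vectors $Z$ and $Z'$. Take $0\ne X\in\mathfrak c_1$. By (10), the nonzero vector $J_{Z'}J_ZX$ lies in $\mathfrak c_1$. The $J^2$-condition for rank one symmetric spaces [CDKR] says that, for $Z\perp Z'$, this vector equals $J_{Z''}X$ for some $Z''\in\mathfrak g_{2\alpha}$. Necessarily $Z''\neq0$, so by (9) it does not commute with $X$. This contradicts the fact that $\mathfrak c_1$ is abelian.

Hence $\mathfrak c_2$ is a line, and we are in case (II). ∎

## References

[BD] J. Berndt, J. C. Díaz-Ramos, *Homogeneous polar foliations of complex hyperbolic spaces*, arXiv:1107.0688.

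[BDT] J. Berndt, J. C. Díaz-Ramos, H. Tamaru, *Hyperpolar homogeneous foliations on symmetric spaces of noncompact type*, J. Differential Geom. 86 (2010), 191–235.

[BT] J. Berndt, H. Tamaru, *Homogeneous codimension one foliations on noncompact symmetric spaces*, J. Differential Geom. 63 (2003).

[BoT] A. Borel, J. Tits, *Groupes réductifs*, Publ. Math. IHÉS 27 (1965).

[CDKR] M. Cowling, A. Dooley, A. Korányi, F. Ricci, *H-type groups and Iwasawa decompositions*, Adv. Math. 87 (1991).

[Da] J. Dadok, *Polar coordinates induced by actions of compact Lie groups*, Trans. Amer. Math. Soc. 288 (1985).

[DDK] J. C. Díaz-Ramos, M. Domínguez-Vázquez, A. Kollross, *Polar actions on complex hyperbolic spaces*, Math. Z. 287 (2017); arXiv:1208.2823.

[DL1] J. C. Díaz-Ramos, J. M. Lorenzo-Naveiro, *Codimension two polar homogeneous foliations on symmetric spaces of noncompact type*, Adv. Math. 472 (2025), 110295.

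[DL2] J. C. Díaz-Ramos, J. M. Lorenzo-Naveiro, *Polar homogeneous foliations on symmetric spaces of rank one*, arXiv:2606.27912.

[DV] M. Domínguez-Vázquez, *Canonical extension of submanifolds and foliations in noncompact symmetric spaces*, Int. Math. Res. Not. (2015).

[Ko1] A. Kollross, *Duality of symmetric spaces and polar actions*, arXiv:1101.1675.

[Ko2] A. Kollross, *Octonions, triality, the exceptional Lie algebra $F_4$ and polar actions on the Cayley hyperbolic plane*, Internat. J. Math. 31 (2020).

[Ko3] A. Kollross, *Polar actions on Damek–Ricci spaces*, arXiv:2008.02606.

[Mo] G. D. Mostow, *On maximal subgroups of real Lie groups*, Ann. of Math. 74 (1961).

[SS] V. Sanmartín-López, I. Solonenko, *Classification of cohomogeneity-one actions on symmetric spaces of noncompact type*, arXiv:2501.05553.

[So1] I. Solonenko, *Homogeneous codimension-one foliations on reducible symmetric spaces of noncompact type*, arXiv:2112.02189.

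[So2] I. Solonenko, *Automorphisms of real semisimple Lie algebras and their restricted root systems*, arXiv:2208.01131.

[Vi] È. B. Vinberg, *The Morozov–Borel theorem for real Lie groups*, Dokl. Akad. Nauk SSSR 141 (1961).

[Wu] B. Wu, *Isoparametric submanifolds of hyperbolic spaces*, Trans. Amer. Math. Soc. 331 (1992).
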